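\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\SG}{\mathrm{SG}}
\newcommand{\CR}{\mathrm{CR}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
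\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\title{Near-critical dimers with arbitrary drift\\ and the sine-Gordon field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the near-critical dimer model with a bounded measurable drift, on Temperleyan isoradial graphs approximating any bounded simply connected domain. We prove that the height function, including its mean, converges in law and in moments to a sine-Gordon field at the free fermion point. The Laplace transform of this field is a ratio of regularised determinants. For gradient drifts this proves the conjecture of Berestycki and Haunschmid-Sibitz with no assumption of convexity, smoothness or boundary regularity. For all other drifts the conjectured action must be supplemented by a term coupling the height to the curl of the drift, which we identify.
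\end{abstract}

\tableofcontents

\section{Introduction; main results}

\subsection{Background and overview}

The dimer model samples a perfect matching of a planar bipartite graph with probability proportional to the product of its edge weights. For critical weights and Temperleyan boundary conditions, its height function converges to a Gaussian free field \cite{Ken,Li,BLR}. In the \textbf{near-critical} model the weights differ from the critical ones by an amount of the order of the mesh $\eps$. Under Temperley's bijection, this gives a \textbf{drift} $\alpha$ to the random walk which generates the spanning tree.

In the plane, Chhita \cite{Chh} showed that the limiting height is not Gaussian. Mason \cite{Mas} matched its two-point function with that of the sine-Gordon field constructed by Bauerschmidt and Webb \cite{BW}. In a bounded domain $\Omega$, Berestycki and Haunschmid-Sibitz \cite{BHS} obtained a scaling limit when $\alpha=\nabla V$ with $\Delta V+|\nabla V|^2\ge0$; see \cite{Rey} for isoradial graphs. Their conjecture, with a phase corrected in \cite{BMR}, is that the limit has the formal law
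\begin{equation}\label{conj}
\exp\Big(z_0\int_\Omega\big\langle e^{2\pi\ii\mathsf h(x)},\ii\alpha(x)\big\rangle\,\dd x\Big)\,\PP^{\mathrm{GFF}}(\dd\mathsf h)
\end{equation}
for some constant $z_0$. Here the free field has winding boundary conditions, and $\sqrt\pi\,\mathsf h$ has the standard normalisation, so that the frequency is the free fermion value $\sqrt{4\pi}$.

The strongest result on this conjecture known to us is due to Berestycki, Mason and Rey \cite{BMR}. They compute the limiting moments of the centred height for smooth $V$ with $\Delta V+|\nabla V|^2>0$, in domains with a straight piece of boundary and in their images under conformal maps analytic up to the boundary. Using the bosonization theorem of Park, Virtanen and Webb \cite{PVW}, they identify the limit with a sine-Gordon field in the unit disc, for a family of drifts whose interaction is a pure cosine. We remove these restrictions. Informally, our result is the following.

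\begin{thm}\label{T:intro}
Let $\Omega$ be any bounded simply connected domain and $\alpha$ any bounded measurable vector field. The near-critical height function converges in law and in moments to the field with formal law
\begin{equation}\label{law}
\exp\Big(\frac1\pi\int_\Omega\big\langle {:}e^{2\pi\ii\mathsf h}{:}\,,\ii\alpha\big\rangle-\int_\Omega \mathsf h\,\curl\alpha\Big)\,\PP^{\mathrm{GFF}}(\dd\mathsf h).
\end{equation}
In particular \eqref{conj} holds for every gradient field. It fails for every other field, whatever the value of $z_0$.
\end{thm}

The precise statements are Theorems \ref{T:SG} and \ref{T:height}. The first of them constructs the field \eqref{law}, so we do not rely on \cite{BMR} or \cite{PVW}.

\paragraph{Heuristics for the curl term.} Orient each dimer from black to white. Let $J$ and $J^*$ be the vector fields formed by the dimers covering primal and dual vertices. By the definition of the height, $J+J^*$ is a rotated gradient of $\mathsf h$, while $J-J^*$ behaves like $e^{2\pi\ii\mathsf h}$. A drift couples to $J$ alone, and hence to both of these. The first coupling is $-\int\mathsf h\curl\alpha$, which cannot be seen when $\alpha=\nabla V$. This explanation is not used in the proofs.

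\paragraph{Method.} We treat the drift and the test function together as a perturbation of the critical Kasteleyn matrix, in the third Schatten class. Only the critical inverse matrix then has to converge. Upper bounds suffice for the drifted one, and these come from random walk estimates that need no sign condition.

The study of dimer heights through determinants of Cauchy--Riemann operators is due to Dub\'edat \cite{Dub}. Treating the height modulo constants separately from its boundary values follows \cite{CLR}. On the continuum side we use the expansion of Brydges and Kennedy \cite{BK} and analyticity in the coupling, as in \cite{BW,PVW}; see \cite{BRV} for the ultraviolet limit of the cosine model at all subcritical frequencies. Proposition \ref{P:gauge} is a rigorous form of the chiral change of variables used in path-integral bosonization \cite{Naon}.

\subsection{Isoradial setup}

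We identify vectors with complex numbers and write $\langle z,z'\rangle=\Re(z\overline{z'})$. Let $\Gamma^\infty$ be an isoradial graph of mesh $\eps$, whose rhombus half-angles lie in $[\theta_0,\pi/2-\theta_0]$ for a fixed $\theta_0>0$. We identify an edge with its midpoint $w$. If the edge is oriented from $x^-$ to $x^+$, and $y^+,y^-$ are the dual vertices on its left and right, then
\[
y^+-y^-=\ii c_w(x^+-x^-),
\]
where $c_w=c_{x^-x^+}$ is the \textbf{critical conductance}. Let $\mu(x)$ be the area of the dual face at $x$. By \cite[Lemma 2.2]{CS}, for $\xi\in\CC$,
\begin{equation}\label{iso}
\sum_{x'\sim x}c_{xx'}(x'-x)=0,\qquad \sum_{x'\sim x}c_{xx'}\langle\xi,x'-x\rangle(x'-x)=2\mu(x)\xi .
\end{equation}
The same holds on the dual graph with conductances $1/c_w$.

Let $\Omega_\eps$ be the interior of a simple cycle of the dual graph, and $b^*$ a vertex of this cycle. Let $\Gamma$, $\Gamma^*$ and $W$ be the primal vertices, dual vertices and edge midpoints in $\overline{\Omega_\eps}$. The \textbf{Temperleyan graph} has black vertices $\Gamma\cup\Gamma^*\setminus\{b^*\}$ and white vertices $W$, each $w$ being joined to the black vertices among $x^\pm,y^\pm$.

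Fix a bounded simply connected domain $\Omega$ and a prime end $\beta^*$. Let $\ph$ and $\ph_\eps$ map $\Omega$ and $\Omega_\eps$ conformally onto the unit disc, sending a fixed point to $0$ with positive derivative.

\begin{assumption}[Domain]\label{A:domain}
We have $\Omega_\eps\subset\Omega$, each compact subset of $\Omega$ lies in $\Omega_\eps$ for small $\eps$, and $\ph_\eps(b^*)\to\ph(\beta^*)$.
\end{assumption}

By Carath\'eodory's theorem, $\ph_\eps\to\ph$ locally uniformly. If $w$ is the midpoint of $xx'$, give the edge $xw$ the weight $c_we^{a(x,x')}$. Give each edge $yw$, $y\in\Gamma^*$, the weight $1$. Call the resulting dimer measure $\PP_a$.

\begin{assumption}[Weights]\label{A:weights}
We have $|a|\le M\eps$ for a constant $M$. The function equal to
\[
\frac1{2\mu(x)}\sum_{x'\sim x}c_{xx'}\,a(x,x')(x'-x)
\]
on the dual face at $x$ converges in the sense of distributions to a vector field $\alpha$.
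\end{assumption}

By \eqref{iso}, the weights $a(x,x')=V(x')-V(x)$ of \cite{BMR} give $\alpha=\nabla V$. Any $\alpha\in L^\infty(\Omega)$ is obtained by pairing $x'-x$ with the average of $\alpha$ on the face at $x$.

The \textbf{height function} $h_\eps$ is constant on each face and vanishes on the outer face. It increases by $1_e-\PP_0(e)$ when one crosses an edge $e$ with its white end on the left. Thus the reference flow is the \emph{critical} one. Any other fixed reference flow, such as the winding flow of \cite{BLR}, changes $h_\eps$ by a deterministic function independent of $a$.

\subsection{The sine-Gordon field and its determinant}

Let $p_s$ be the Dirichlet heat kernel of $\Delta$ in $\Omega$, and put $G_t=\int_t^\infty p_s\,\dd s$ and $G=\int_0^\infty p_s\,\dd s$. Let $\PP^t$ be the law of the centred Gaussian field with covariance $G_t/\pi$. Let $g:\Omega\to\HH$ be conformal with $g(\beta^*)=\infty$, and let $\CR=2\Im g/|g'|$ be the conformal radius. For a vector field $B$ put $\tilde B=Be^{\ii\arg g'}$. For $A\in C_c^\infty(\Omega;\CC)$ and bounded compactly supported $B$, define
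\begin{equation}\label{reg}
\PP^t_{A,B}(\dd h)\propto\exp\Big(\frac1\pi\int_\Omega\big\langle c_te^{2\pi\ii h},\ii\tilde B\big\rangle-(h,\curl A)\Big)\PP^t(\dd h),\qquad c_t=\frac{e^{\gamma_{\rm Euler}/2}}{2\sqrt t}.
\end{equation}
The constant $c_t$ makes the $\PP^t$-mean of $c_te^{2\pi\ii h}$ converge to $1/\CR$, locally uniformly. For $A=B=\alpha$, \eqref{reg} is the regularisation of \eqref{law}, with $\mathsf h=h-\frac1{2\pi}\arg g'$ carrying the winding boundary conditions.

Now let $A,B\in L^2(\Omega;\CC)$. Let $\psi_A\in H_0^1(\Omega)$ solve $\Delta\psi_A=\curl A$, that is, $\int\langle\nabla\psi_A,\nabla\chi\rangle=\int\langle A,\ii\nabla\chi\rangle$ for all $\chi\in H^1_0(\Omega)$. Transport $A$ to $\HH$ by $A_\HH\circ g=A/\overline{g'}$, which preserves the $L^2$ norm, and extend it to $\CC$ by $A_\HH(\bar\zeta)=\overline{A_\HH(\zeta)}$. Do the same for $B$. Functions $\psi\in H^1_0(\Omega)$ are transported by composition and extended oddly. In formulas on $\CC$ we drop the subscript $\HH$.

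Let $RF(\zeta)=F(\bar\zeta)$, and let $\cC=(2\bar\partial)^{-1}$, with kernel $\cC(\zeta,\zeta')=1/(2\pi(\zeta-\zeta'))$. Write $\cC=|\nabla|^{-1/2}U|\nabla|^{-1/2}$, where $U$ is a unitary Fourier multiplier on $L^2(\CC)$. Set
\begin{gather}
T(A,B)=U|\nabla|^{-1/2}(A-BR)|\nabla|^{-1/2},\qquad \cD(A,B)={\det}_3\big(1-T(A,B)\big),\notag\\
\cZ(A,B)=\exp\Big(\frac1{2\pi}\|\nabla\psi_A\|_2^2+\ell_B(\psi_A)\Big)\cD(A,B),\qquad \ell_B(\psi)=\frac2\pi\int_\Omega\frac{\psi\,\Re\tilde B}{\CR}.\label{Z}
\end{gather}
Lemma \ref{L:det} shows that $\cZ$ is well defined and positive.

\begin{thm}\label{T:SG}
For all $A,B\in L^2(\Omega;\CC)$ there is a unique law $\PP^\SG_{A,B}$ on distributions in $\Omega$ such that
\begin{equation}\label{laplace}
\EE^\SG_{A,B}\,e^{(h,f)}=\frac{\cZ(A+\ii\nabla Gf,B)}{\cZ(A,B)},\qquad f\in C_c^\infty(\Omega;\RR).
\end{equation}
\begin{enumerate}
\item[(i)] If $A\in C_c^\infty$ and $B$ is bounded with compact support, then $\PP^t_{A,B}\to\PP^\SG_{A,B}$ as $t\to0$.
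\item[(ii)] The law $\PP^\SG_{A,B}$ is continuous in $(A,B)\in L^2\times L^2$.
\item[(iii)] It is the law of $h+\psi_A/\pi$, where $h$ has law $\PP^\SG_{0,Be^{-2\ii\psi_A}}$. Moreover it determines $\curl A$.
\end{enumerate}
In (i) and (ii) the finite-dimensional marginals converge together with their Laplace transforms.
\end{thm}

Thus $\PP^\SG_{A,B}$ is obtained from \eqref{reg} by removing first the ultraviolet cutoff and then the spatial one, in the same order as in \cite{BMR,PVW}.

\subsection{Scaling limit of the height function}

\begin{thm}\label{T:height}
Under Assumptions \ref{A:domain} and \ref{A:weights}, $h_\eps$ converges in law to $\PP^\SG_{\alpha,\alpha}$ in $H^{-s}_{\rm loc}(\Omega)$, for every $s>0$. All joint moments of the variables $(h_\eps,f)$, $f\in C_c^\infty(\Omega)$, converge as well.
\end{thm}

By Theorem \ref{T:SG}(iii), the limit is $\PP^\SG_{0,\alpha}$ if $\curl\alpha=0$, and otherwise it differs from $\PP^\SG_{0,B}$ for every $B$. This gives Theorem \ref{T:intro}. Since the means converge, so does the centred height function.

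\begin{rmk}
Take the unit disc and $\alpha(z)=\omega\ii z$ with $\omega\in\RR$. To first order in $\omega$, the limiting mean height at $0$ is $\psi_\alpha(0)/\pi+\ell_\alpha(G(0,\cdot))$. These two terms equal $-\omega/2\pi$ and $(\pi^2/6-1)\omega/2\pi$, so the curl term decides the sign.
\end{rmk}

\section{Analysis of the Kasteleyn matrix with drift}

In this section a \textbf{drift} is any $a(x,x')$ with $|a|\le M\eps$. The positive constants $C,\kappa$ may change from line to line. They depend only on $\Omega,\theta_0,M$ and on any compact set named in the statement. In estimates, distances between points are replaced by their maximum with $\eps$. We write $d(z)=\dist(z,\partial\Omega_\eps)\vee\eps$, $D(z,r)$ for a disc, and $|E|=\sum_{x\in E}\mu(x)$.

\subsection{Kasteleyn matrix and one-forms}

Set $K_0(w,x^\pm)=\pm1$ and $K_0(w,y^\pm)=\mp1/c_w$, and let $K_a$ be obtained by multiplying the entry of each edge by $e^a$. The product of the signs around each face is negative, so $K_a$ is a Kasteleyn matrix once row $w$ is multiplied by $c_w$. The local statistics formula (see \cite{Ken}) gives, for distinct edges $e_j=b_jw_j$,
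\begin{equation}\label{local}
\EE_a\prod_j\big(1_{e_j}-\PP_a(e_j)\big)=\prod_jK_a(w_j,b_j)\;\det\big[K_a^{-1}(b_i,w_j)1_{i\ne j}\big].
\end{equation}

We regard functions on $W$ as one-forms, with $\|\omega\|^2=\sum c_w\omega(w)^2$. For a function $u$ on primal vertices put $\dd u(w)=u(x^+)-u(x^-)$. Each edge leaving $\Gamma$ has its own outer endpoint, called a boundary point. For $u$ on $\Gamma$ (extended by zero) and $v$ on $\Gamma^*$ with $v(b^*)=0$, we have $K_0(u,v)=\dd u+{*\dd v}$, where ${*\dd v}(w)=-(v(y^+)-v(y^-))/c_w$. The two terms are orthogonal.

Let $\eta_b(w)=K_a^{-1}(b,w)/c_w$. The identity $K_a^{-1}K_a=1$ says that $\eta_b$ is the unique one-form with
\begin{equation}\label{eta}
-\sum_{x'\sim x}c_{xx'}e^{a(x,x')}\eta_b(x,x')=1_{x=b}\quad(x\in\Gamma),\qquad -\oint_y\eta_b=1_{y=b}\quad(y\in\Gamma^*\setminus\{b^*\}).
\end{equation}
Here $\oint_y$ sums over the edges of $W$ around $y$, oriented counterclockwise.

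\subsection{Random walk estimates}

Let $\mathsf X$ be the continuous-time walk with generator
\[
L_aH(x)=\mu(x)^{-1}\sum_{x'\sim x}c_{xx'}e^{a(x,x')}\big(H(x')-H(x)\big).
\]
Denote its law by $\mathbf P^a_x$ and its exit time from $\Gamma$ by $\tau$. Define its Green function by $G_ak(x)=\sum_{x'}G_a(x,x')k(x')\mu(x')=\mathbf E^a_x\int_0^\tau k(\mathsf X_t)\dd t$. (In this section $G_0$ is this discrete function for $a=0$.) We use three facts about $a=0$, from \cite[Theorem 2.5, Corollary 2.9, Propositions 3.1 and 2.11]{CS}.
\begin{enumerate}
\item[(F1)] On $\Gamma^\infty$ and on its dual, the free Green function is $\frac1{2\pi}\log|x-x'|+O(\eps^2/|x-x'|^2)$.
\item[(F2)] A harmonic function $H$ on $D(z,r)$ has $|\dd H|\le C\eps r^{-1}\osc H$ on $D(z,r/2)$. Bounded sequences of harmonic functions have subsequences converging locally uniformly, together with their difference quotients, to a harmonic function.
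\item[(F3)] The walk from $x$ leaves $D(x,r)$ before time $\tau$ with probability at most $C(d(x)/r)^\kappa$.
\end{enumerate}

\begin{lem}\label{L:walk}
Let $a$ be a drift, and put $k_b=1/d+1/|\cdot-b|$.
\begin{enumerate}
\item[(i)] The bound (F3) holds under $\mathbf P^a_x$.
\item[(ii)] For $E\subset\Gamma$ and any $b$, we have $G_a(k_b1_E)(x)\le C(d(x)|E|)^\kappa$.
\item[(iii)] If $L_aH=0$ on $D(z,r)\subset\Omega_\eps$, then $|\dd H|\le C\eps r^{-1}\osc H$ on $D(z,r/2)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The jump rates under $\mathbf P^a$ and $\mathbf P^0$ are $O(\eps^{-2})$ and have ratio $1+O(\eps)$. So on $[0,t]$ each law has a density with respect to the other with second moment at most $e^{Ct}$. By \eqref{iso}, the critical walk leaves a disc of radius $r$ in mean time $O(r^2)$. Cauchy--Schwarz and the Markov property then give $\mathbf P^a_x(\tau>t)\le Ce^{-\kappa t}$. Hence, for an event $\mathcal A$ determined by the stopped walk,
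\[
\mathbf P^a_x(\mathcal A)\le e^{Ct}\,\mathbf P^0_x(\mathcal A)^{1/2}+Ce^{-\kappa t}.
\]
Optimising over $t$ gives $\mathbf P^a_x(\mathcal A)\le C\,\mathbf P^0_x(\mathcal A)^\kappa$, which proves (i).

(ii) Taking $r=\sqrt{d(x)}$ in (F3) gives $\mathbf P^0_x(\tau>t)\le Cd(x)^\kappa+Cd(x)/t$. By the last two estimates, $\mathbf E^a_x\tau\le Cd(x)^\kappa$. For $k\ge0$, cutting time into unit intervals and using Kac's moment formula gives
\[
\sup G_ak\le C\sup_x\Big(\mathbf E^0_x\Big(\int_0^\tau k(\mathsf X_t)\dd t\Big)^2\Big)^{1/2}\le C\sup G_0k .
\]
By (F1) and the maximum principle, $G_0(x,x')\le C(1+|\log|x-x'||)$. Thus $G_01_E\le C|E|^{1/2}$ and $G_0(|\cdot-b|^{-3/2})\le C$.

From a point with $d\le r$, (F3) shows that the critical walk is killed with probability at least $1/2$ before moving a distance $Cr$, and this takes mean time $O(r^2)$. Therefore $G_01_{\{d\le r\}}\le Cr^2$, and summing over dyadic $r$ gives $G_0(d^{-3/2})\le C$. Finally, by H\"older's inequality,
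\[
G_a(k_b1_E)\le\big(G_ak_b^{3/2}\big)^{2/3}(G_a1_E)^{1/3}\le C\min\big(d^\kappa,|E|^{1/2}\big)^{1/3}.
\]

(iii) Write $|\nabla H|=|\dd H|/\eps$, so that $|L_0H|\le C\max|\nabla H|$ over the adjacent edges. On a disc $D(w,\rho)$, subtract from $H$ the convolution of $1_{D(w,\rho)}L_0H$ with the free Green function minus $\frac1{2\pi}\log\rho$. The result is harmonic, so (F1) and (F2) give
\[
|\nabla H(w)|\le C\rho^{-1}\osc H+C\rho\max_{D(w,2\rho)}|\nabla H| .
\]
Apply this at the edge maximising $\dist(w,\partial D(z,r))|\nabla H(w)|$, with $\rho$ a small fixed multiple of this distance. The last term is then absorbed in the left-hand side. (If $\rho=O(\eps)$, use $|\dd H|\le\osc H$ instead.)
\end{proof}

\subsection{Bounds and convergence for the inverse matrix}

We use the following consequence of Wolff's lemma \cite[Section 2.2]{Pom}: a connected subset of $\Omega_\eps$ of small diameter has an image of small diameter under $\ph_\eps$, uniformly in $\eps$.

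\begin{prop}\label{P:bounds}
For every drift $a$ and all $b,w$,
\begin{equation}\label{K1}
|K_a^{-1}(b,w)|\le C\eps\,k_b(w).
\end{equation}
If $\ph_\eps(w)$ is at distance at least $\delta$ from $\ph_\eps(b)$ and $\ph_\eps(b^*)$, then
\begin{equation}\label{K2}
|K_a^{-1}(b,w)|\le C_\delta\,\eps\,d(w)^{\kappa-1}.
\end{equation}
Under the same condition, the $\RR/\ZZ$-valued primitive of $\eta_b$ vanishing on the boundary is within $C_\delta d(w)^\kappa$ of $0$ at the endpoints of $w$.
\end{prop}

\begin{proof}
The proof rests on the following description of $\eta_b$.
\begin{enumerate}
\item[(P)] If $b\in\Gamma$, then $\eta_b=\dd\Phi$ with $\Phi=G_a(\cdot,b)=\frac1{2\pi}\log^+(d(b)/|\cdot-b|)+O(1)$.

If $b\in\Gamma^*$, let $\gamma$ be a simple dual path following a given ray from $b$ to within $O(\eps)$, stopped at its first boundary vertex $p$. Then there is $\Phi$ with $|\Phi|\le C$ such that $\eta_b-\dd\Phi$ is $\pm1$ on the edges crossed by $\gamma$ and $0$ elsewhere. Its boundary values are integers, constant on each of the two arcs between $p$ and $b^*$.
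\end{enumerate}

\emph{Step 1: (P) holds for $a=0$.} Let $b\in\Gamma$. By (F1),
\[
G_0(x,b)=\tfrac1{2\pi}\mathbf E^0_x\log\big(|\mathsf X_\tau-b|/|x-b|\big)+O(1).
\]
We have $|\mathsf X_\tau-b|\ge d(b)$, and (F3) gives $\mathbf E^0_x\log|\mathsf X_\tau-b|\le\log(d(b)+|x-b|)+C$. As $G_0\ge0$, the claim follows.

Let $b\in\Gamma^*$. The rotated gradient $\eta^\infty_y$ of the free dual Green function with pole $y$, suitably signed, solves \eqref{eta} on the whole plane. By (F1) it equals $-\frac1{2\pi}\dd\arg(\cdot-y)+O(\eps^2/|w-y|^2)$. So $\eta_b^\infty-\eta_p^\infty$ has a primitive $\Psi$ on the plane cut along $\gamma$, vanishing at infinity. Integrate along a ray moving away from the segment $[b,p]$. The main term contributes the angle subtended by this segment, and the errors sum to $O(1)$. Hence $\Psi$ is bounded.

Subtract from $\Psi$ the harmonic function on $\Gamma$ which makes its boundary values $0$ on one arc and $\pm1$ on the other. The result $\Phi$ is bounded by the maximum principle. For the right choice of sign, the associated form satisfies \eqref{eta} at $p$ as well as at all other vertices, so it is $\eta_b$.

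\emph{Step 2: for any $a$, (P) implies the proposition.} Given $w$, take the ray pointing away from $w$. Then $\Phi$ is $L_a$-harmonic with bounded oscillation on the disc about $w$ of radius $\frac12\min(d(w),|b-w|)$. Lemma \ref{L:walk}(iii) gives \eqref{K1}. If this radius is $O(\eps)$, the bound follows directly from (P).

Next choose $\rho=\rho(\delta)$ so that the component of $w$ in $\Omega_\eps\cap D(w,2\rho)$ is mapped by $\ph_\eps$ into $D(\ph_\eps(w),\delta/2)$. Let $\mathcal N$ be the component of $w$ in $\Omega_\eps\cap D(w,\rho)$. The path $\gamma$ starts outside the larger component and moves away from $w$, so it avoids $\mathcal N$. Thus $\Phi$ is $L_a$-harmonic on $\mathcal N$. It is bounded there by $C_\delta$; for $b\in\Gamma$ this uses the Schwarz bound $|\ph_\eps(x)-\ph_\eps(b)|\le 2|x-b|/d(b)$.

The boundary values of $\Phi$ adjacent to $\mathcal N$ all equal one integer $n$. Otherwise a crosscut in $\mathcal N$ would separate $b$ from $b^*$, which is impossible inside $D(\ph_\eps(w),\delta/2)$. If $d(w)\le\rho/8$, Lemma \ref{L:walk}(i) gives $|\Phi-n|\le C_\delta d(w)^\kappa$ on $D(w,d(w)/2)$ and at the endpoints of $w$. Lemma \ref{L:walk}(iii) then gives \eqref{K2}. If $d(w)>\rho/8$, then \eqref{K2} follows from \eqref{K1} and the Schwarz bound, and the last assertion is trivial.

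\emph{Step 3: (P) holds for every drift.} Let $\eta_b^0$ be the critical form. By \eqref{eta}, $\eta_b-\eta_b^0=\dd H$ with $H=0$ on the boundary, and
\[
\mu(x)L_aH(x)=-\sum_{x'\sim x}c_{xx'}\big(e^{a(x,x')}-1\big)\eta_b^0(x,x').
\]
The critical case of \eqref{K1} gives $|L_aH|\le Ck_b$. So $|H|\le C$ by Lemma \ref{L:walk}(ii), and we add $H$ to the critical $\Phi$.
\end{proof}

Define a real-linear map $\mathcal K(z,w)$ of $\CC$ by
\[
\mathcal K(z,w)\xi=\frac1{2\pi}\bigg(\frac{g'(w)\xi}{g(z)-g(w)}-\frac{\overline{g'(w)\xi}}{g(z)-\overline{g(w)}}\bigg).
\]
Let $\mathrm{pr}_b=\Re$ for $b\in\Gamma$ and $\mathrm{pr}_b=\Im$ for $b\in\Gamma^*$. For domains with a straight piece of boundary, the next result goes back to \cite{Ken,Li}.

\begin{prop}\label{P:critical}
Locally uniformly for $b\ne w$ in $\Omega$,
\[
K_0^{-1}(b,w)=c_w\,\mathrm{pr}_b\big[\mathcal K(b,w)(x^+-x^-)\big]+o(\eps).
\]
\end{prop}

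\begin{proof}
Let $b\to z\in\Omega$. The claim is that $\eta_b$ converges to the differential of $\Theta_z$, where
\[
\Theta_z=G(\cdot,z)\quad(b\in\Gamma),\qquad \Theta_z=-\tfrac1{2\pi}\arg\big[(g-g(z))(g-\overline{g(z)})\big]\quad(b\in\Gamma^*).
\]
Near $b$, subtracting the whole-plane singularity from the primitive of $\eta_b$ leaves a harmonic function. Its oscillation is bounded, by \eqref{K1} and the maximum principle. By (F1), (F2) and \eqref{K1}, along a subsequence the $\RR/\ZZ$-valued primitive converges with its difference quotients to some $\Theta$, and $\Theta-\Theta_z$ lifts to a real harmonic function on $\Omega$. Transport this function to $\HH$ and call it $H$.

By the last assertion of Proposition \ref{P:bounds}, $\dist(H,\ZZ)\to0$ at every point of $\RR$. By connectedness $H$ has a constant boundary value, so it extends to $\CC$ by reflection. By \eqref{K1} and Koebe's theorem, the entire function $\partial H$ satisfies $|\partial H(\zeta)|\le C/|\Im\zeta|$. Averaging $\log|\partial H|$ over large circles shows that $\partial H=0$.
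\end{proof}

\subsection{Bounds on height correlations}

\begin{lem}\label{L:cov}
Let $a$ be a drift.
\begin{enumerate}
\item[(i)] Suppose $\ph_\eps(z_1),\dots,\ph_\eps(z_n),\ph_\eps(b^*)$ are at mutual distances at least $\delta$, and each $d(z_j)$ is small enough depending on $\delta$. Then
\[
\Big|\EE_a\prod_j\big(h_\eps(z_j)-\EE_ah_\eps(z_j)\big)\Big|\le C_{n,\delta}\prod_jd(z_j)^\kappa .
\]
\item[(ii)] For points $z,z'$ and an edge $e$ in a compact subset of $\Omega$,
\[
|\Cov_a(h_\eps(z),1_e)|\le\frac{C\eps}{|z-e|},\qquad|\Cov_a(h_\eps(z),h_\eps(z'))|\le C(1+|\log|z-z'||).
\]
\item[(iii)] For all $z\in\Omega_\eps$ and $E\subset\Gamma$,
\[
\eps\sum_{x\in E}\sum_{w\sim x}|\Cov_a(h_\eps(z),1_{xw})|\le C(d(z)|E|)^\kappa,\qquad|\EE_ah_\eps(z)|\le Cd(z)^\kappa .
\]
\end{enumerate}
\end{lem}

\begin{proof}
We write each height as the sum of its increments along a path to the boundary, and apply \eqref{local}. A piece of path of length $\eps$ crosses $O(1)$ edges.

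(i) Join each $z_j$ to a nearest point of $\partial\Omega_\eps$ by a segment. These segments have small images under $\ph_\eps$, so \eqref{K2} applies to every entry of the determinant. The sum over the white vertices along the $j$th segment is at most $C_\delta\int_0^{d(z_j)}t^{\kappa-1}\dd t$.

(ii) In the coordinate $\ph$, move in a straight line from $z$, in a direction within $\pi/4$ of the one pointing away from $e$ (or from $z'$). Stop on a fixed circle close to the unit circle, and finish with a segment as in (i). The direction can be chosen so that this segment stays away from $\ph(\beta^*)$. For the second bound, construct a path from $z'$ in the same way.

By \eqref{K1}, the bulk parts contribute at most
\[
C\sum_{j\ge0}\frac{\eps^2}{(|z-e|+j\eps)^2}\qquad\text{and}\qquad C\sum_{0\le j,k\le C/\eps}\frac{\eps^2}{(|z-z'|+(j+k)\eps)^2}
\]
respectively. By \eqref{K2}, the terms involving a final segment contribute $O(\eps)$ and $O(1)$ respectively.

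(iii) Let $p$ be a boundary point nearest to $z$. The square with diagonal $[z,p]$ provides two paths from $z$ to $p$. For each $x$, use the path on the side of this diagonal opposite to $x$. For an edge $b'w'$ crossed by it, put
\[
t=d(w')\asymp|w'-p|,\qquad s=\min(|w'-z|,|w'-p|).
\]
Then $|x-w'|\ge s/C$. We fix $b'w'$ and sum over the relevant $x\in E$.

By \eqref{K1}, the vertices with $|x-w'|\le t/2$ contribute at most
\[
C\eps\sum_x\frac{\mu(x)}{|x-w'|^2}\le C\eps s^{-1/2}\sum_{x\in E}\frac{\mu(x)}{|x-w'|^{3/2}}\le C\eps s^{-1/2}|E|^{1/4}.
\]
This also covers the term $xw=b'w'$, which can occur only when $s=O(\eps)$.

The remaining vertices contribute at most $C\sum_x\mu(x)k_{b'}(x)|\dd G_a(\cdot,x)(w')|$. Choosing signs, this sum is $\dd H(w')$ for a function $H=G_ak$, where $|k|\le k_{b'}1_E$ and $k=0$ on $D(w',t/2)$. By Lemma \ref{L:walk}(ii) and (iii), it is at most $C\eps t^{\kappa-1}|E|^\kappa$.

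Summing along the two paths gives the first bound. The second follows from it and from
\[
\EE_ah_\eps(z)=\int_0^1\Cov_{\theta a}\Big(h_\eps(z),\sum_ea(e)1_e\Big)\dd\theta.\qedhere
\]
\end{proof}

\section{Scaling limit of determinants and height function}

\subsection{The continuum determinant}

Let $\|\cdot\|_{S_p}$ denote the Schatten norm. We recall from \cite[Chapter 9]{Sim} that $\det_3(1-T)$ is analytic on $S_3$, and is bounded and Lipschitz on bounded sets with dimension-free constants. It vanishes exactly when $1-T$ has a kernel, and equals $\exp(-\sum_{n\ge3}\Tr T^n/n)$ for small $T$.

\begin{lem}\label{L:det}
We have $\|T(A,B)\|_{S_3}\le C(\|A\|_2+\|B\|_2)$. The function $\cZ$ is positive and continuous on $L^2\times L^2$, and bounded on bounded sets. For bounded compactly supported coefficients and $n\ge3$, the trace of $\prod_{j\le n}T(A_j,B_j)$ is the cyclic integral of the kernels of $(A_j-B_jR)\cC$.
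\end{lem}

\begin{proof}
Let $m=|A|+|B|$ on $\CC$, and $Y=m^{1/2}|\nabla|^{-1/2}$. Cwikel's inequality \cite[Theorem 4.2]{Sim} bounds the weak $S_4$ norm of $Y$, and hence $\|Y\|_{S_6}$, by $C\|m\|_2^{1/2}$. Since
\begin{equation}\label{factor}
T(A,B)=UY^*\Big(\frac Am-\frac BmR\Big)Y,
\end{equation}
the Schatten bound follows. Hardy's inequality in $\HH$ gives $|\ell_B(\psi)|\le C\|B\|_2\|\nabla\psi\|_2$. So $\cZ$ is continuous and bounded on bounded sets.

For the traces, replace $U$ by $Ue^{t\Delta}$. This multiplies the kernel of $\cC$ by $1-e^{-|\zeta-\zeta'|^2/4t}$, so the localised operators are Hilbert--Schmidt and the formula holds. As $t\to0$ the operators converge in $S_3$. The integrals converge too, because $\prod_j|\zeta_j-\zeta_{j+1}|^{-1}$ is locally integrable for $n\ge3$.

The operator $T$ commutes with the antilinear involution $F\mapsto-\overline{RF}$, so $\cD$ is real. It remains to show that $\cD\ne0$, for which we use a Liouville argument from \cite{NRT}. A kernel of $1-T$ would give a nonzero $F\in\dot H^{1/2}\subset L^4$ with $RF=-\bar F$ and $2\bar\partial F=AF+B\bar F=qF$, where $q\in L^2$. Write $q=q_1+q_2$, with $q_1$ bounded and compactly supported and $\|q_2\|_2$ small. Then $H=e^{-\cC q_1}F\in L^4$ satisfies $H=\cC(q_2H)$. The Hardy--Littlewood--Sobolev inequality gives $\|H\|_4\le C\|q_2\|_2\|H\|_4$, so $H=0$, a contradiction.
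\end{proof}

For $A\in C_c^\infty(\Omega)$ put $\lambda=\cC A$. Then $2\bar\partial\lambda=A$, $\lambda(\bar\zeta)=\overline{\lambda(\zeta)}$ and $\Im\lambda=\psi_A$. For $j\ge0$,
\begin{equation}\label{kernel}
\cC(A\cC)^j(\zeta,\zeta')=\cC(\zeta,\zeta')\frac{(\lambda(\zeta)-\lambda(\zeta'))^j}{j!}.
\end{equation}
Indeed, by induction both sides have the same $\bar\partial_\zeta$ derivative, and both vanish at infinity. We also record that
\begin{equation}\label{ell}
\ell_B(\psi)=\int_\CC B(\zeta)\,\cC(\bar\zeta,\zeta)\,(-2\ii\psi(\zeta)).
\end{equation}

\subsection{Convergence of discrete determinants}

We now let $a$ be a real function on all edges of the Temperleyan graph. Call a family $a=a_\eps$ \textbf{admissible with limit $(A,B)$} if $a=O(\eps)$, the edges $yw$ on which $a\ne0$ lie in a fixed compact subset of $\Omega$, and, as distributions,
\[
\sum_{xw}c_wa(xw)(x'-x)\delta_x\to A+B,\qquad\sum_{yw}c_w^{-1}a(yw)(y'-y)\delta_y\to A-B.
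\]
Here $x'$ and $y'$ are the vertices opposite to $x$ and $y$ across $w$. The drift of Assumption \ref{A:weights} has limit $(\alpha,\alpha)$. For $A\in C_c^\infty(\Omega)$, the family $a^A(bw)=\int_b^w\langle A,\dd z\rangle$ has limit $(A,0)$, by \eqref{iso}. Put
\[
X_a=\sum_ea(e)\big(1_e-\PP_0(e)\big),\qquad P_a(w,b)=a(bw)K_0(w,b),\qquad S_a=K_0^{-1}P_a .
\]
Stokes' theorem on each face, and \eqref{local}, give
\begin{equation}\label{stokes}
X_{a^A}=-(h_\eps,\curl A),\qquad\Cov_0(X_a,X_{a'})=\sum_ea(e)a'(e)\PP_0(e)-\Tr(S_aS_{a'}).
\end{equation}

\begin{lem}\label{L:S3}
Fix a compact set $\Lambda_0\subset\Omega$. There is a Hilbert structure, independent of $a$, for which $\|S_a\|_{S_3}\le C\|a\|_\infty/\eps$ whenever the dual part of $a$ is supported in $\Lambda_0$. If $a$ is a drift supported at the vertices of $E\subset\Gamma$, then $\|S_a\|_{S_3}\le C|E|^\kappa$.
\end{lem}

\begin{proof}
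Extend $u:\Gamma\to\RR$ affinely to the triangles $xwy$. At a white or dual vertex use the average of the adjacent primal values, or $0$ if the vertex is on $\partial\Omega_\eps$. This gives a function in $H_0^1(\Omega_\eps)$ with Dirichlet energy at most $C\|\dd u\|^2$. Extend $v:\Gamma^*\to\RR$ similarly to a smooth connected compact neighbourhood $\Lambda\subset\Omega$ of $\Lambda_0$, and let $\bar v$ be its average there. On pairs $F=(u,v)$ use the norm
\[
\|F\|^2=\|\dd u\|^2+\|{*\dd v}\|^2+\bar v^2 .
\]
We allow $v(b^*)\ne0$. The operator $S_a$ ignores this value and returns a pair vanishing at $b^*$, so traces and determinants are unaffected.

Compare by min--max with the Dirichlet spectrum of a disc containing $\Omega$ and the Neumann spectrum of $\Lambda$. This shows that the map $F\mapsto(u,v1_{\Lambda_0})\in\ell^2(\mu)$ has $k$th singular value at most $Ck^{-1/2}$. So $P_a$, as a map into one-forms, has $S_{5/2}$ norm at most $C\|a\|_\infty/\eps$. For a drift supported on $E$, the embedding $H_0^1\subset L^4$ bounds its operator norm by $C|E|^{1/4}$. Thus $P_a$ satisfies both of the claimed $S_3$ bounds.

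If $(u',v')=S_aF$, then $\|\dd u'\|^2+\|{*\dd v'}\|^2=\|P_aF\|^2$. It remains to bound the rank-one map $F\mapsto\overline{v'}$. Averaging \eqref{K1} over $b\in\Lambda$ gives $|\overline{v'}|\le C\eps\sum_w|P_aF(w)|/d(w)$. Hardy's inequality holds in simply connected domains with a universal constant \cite{Anc}, so $\sum_x\mu(x)u(x)^2/d(x)^2\le C\|\dd u\|^2$. By Cauchy--Schwarz the rank-one map has norm at most $C\|a\|_\infty/\eps$, and at most $C|E|^{1/2}$ in the second case.
\end{proof}

\begin{prop}\label{P:det}
If $a$ is admissible with limit $(A,B)$, then $\det_3(1+S_a)\to\cD(A,B)$.
\end{prop}

\begin{proof}
By Lemmas \ref{L:det} and \ref{L:S3}, restricting $a$ to a large finite union of squares in $\Omega$ changes both sides by a small amount, uniformly for small $\eps$. So we may assume that $a$ has compact support. We have
\[
\Tr S_a^n=\sum_{b_1w_1,\dots,b_nw_n}\prod_jP_a(w_j,b_j)K_0^{-1}(b_j,w_{j+1}),
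\]
with cyclic indices. For $n\ge3$, \eqref{K1} dominates this sum by the integral of $C\prod_j|z_j-z_{j+1}|^{-1}$. Neighbourhoods of the diagonals therefore contribute little, uniformly in $\eps$, and elsewhere Proposition \ref{P:critical} applies.

The measures $\sum_{bw}c_wP_a(w,b)(x^+-x^-)\mathrm{pr}_b\,\delta_w$ take values in the real-linear maps of $\CC$. By admissibility they converge weakly to the field of maps
\[
F\mapsto-(A+B)\Re F-\ii(A-B)\Im F=-(AF+B\bar F).
\]
So $\Tr S_a^n$ converges to the cyclic integral of the real trace of these maps alternating with $\mathcal K$.

Pass to $\HH$, and write each real-linear map as a complex $2\times2$ matrix acting on $(F,-\bar F)$, with the two components placed at $\zeta$ and $\bar\zeta$. This turns $\mathcal K$ into $\cC$, and $F\mapsto AF+B\bar F$ into $A-BR$. Hence $\Tr S_a^n\to(-1)^n\Tr T(A,B)^n$. The entire functions $\nu\mapsto\det_3(1+\nu S_a)$ are locally bounded by Lemma \ref{L:S3}, and their Taylor coefficients converge. Vitali's theorem concludes the proof.
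\end{proof}

\begin{prop}\label{P:cov}
If $a$ is admissible with limit $(A,B)$, and $f\in C_c^\infty(\Omega)$ has $\int f=0$, then
\[
\Cov_0\big((h_\eps,f),X_a\big)\to\frac1\pi\int_\Omega\langle A,\ii\nabla Gf\rangle+\ell_B(Gf).
\]
\end{prop}

\begin{proof}
By Lemma \ref{L:cov}(iii) we may assume that $a$ has compact support. Suppose first that $f=-\curl A'$, with $A'\in C_c^\infty$ supported away from $a$. Put $\lambda=\cC A'$ and $\psi=\Im\lambda=Gf$. By \eqref{stokes} the covariance is $-\Tr(S_{a^{A'}}S_a)$. The previous proof applies with $n=2$, since the supports are disjoint. By \eqref{kernel} the limit is
\[
-\int_\CC A\,(\cC A'\cC)(\zeta,\zeta)+\int_\CC B\,(\cC A'\cC)(\bar\zeta,\zeta)=-\frac1{2\pi}\int_\CC A\,\partial\lambda+\ell_B(\psi).
\]
On the support of $A$ the function $\lambda$ is holomorphic, so $\partial\lambda=\ii\overline{\nabla\psi}$. This gives the stated formula.

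In general, split $a$ into its restrictions $a_Q$ to squares $Q$ of side $\delta$. Let $\chi_Q$ be a smooth cutoff equal to $1$ on $2Q$ and supported in $3Q$. Let $\varrho_Q$ be one of two fixed smooth probability densities with disjoint supports, chosen to vanish on $3Q$. The function
\[
f_Q=f-f\chi_Q+\Big(\int f\chi_Q\Big)\varrho_Q
\]
has mean zero and vanishes on $2Q$. Since the complement of a square in $\Omega$ is connected, $f_Q$ is the curl of a field in $C_c^\infty(\Omega)$ supported away from $Q$. So the first case applies to $f_Q$ and $a_Q$.

By Lemma \ref{L:cov}(ii), $\Cov_0((h_\eps,f-f_Q),X_{a_Q})=O(\delta^3)$. The limiting expression obeys the same bound, as its kernel is locally $O(1/|z-z'|)$. The total error is $O(\delta)$, and we let $\delta\to0$.
\end{proof}

\subsection{Test functions of mean zero}

\begin{prop}\label{P:zero}
Under Assumptions \ref{A:domain} and \ref{A:weights}, if $f=-\curl A$ with $A\in C_c^\infty(\Omega)$, then
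\[
\EE_ae^{(h_\eps,f)}\to\frac{\cZ(\alpha+A,\alpha)}{\cZ(\alpha,\alpha)}.
\]
\end{prop}

\begin{proof}
For any admissible $a'$ put $\widehat{a'}=e^{a'}-1$, which is admissible with the same limit. Kasteleyn's theorem gives
\[
\EE_0\,e^{\sum_e a'(e)1_e}=\det(1+S)={\det}_3(1+S)\,e^{\Tr S-\frac12\Tr S^2},\qquad S=S_{\widehat{a'}}.
\]
Use $\Tr S=\sum_e\widehat{a'}(e)\PP_0(e)$ and \eqref{stokes}. Since $\widehat{a'}-\frac12\widehat{a'}^{\,2}-a'=O(\eps^3)$ and there are $O(\eps^{-2})$ edges, we get
\begin{equation}\label{expand}
\log\EE_0e^{X_{a'}}=\tfrac12\Var_0X_{\widehat{a'}}+\log{\det}_3(1+S_{\widehat{a'}})+O(\eps).
\end{equation}
The left-hand side of the proposition is $\EE_0e^{X_{a+a^A}}/\EE_0e^{X_a}$, so we apply \eqref{expand} twice.

Write $e^{a+a^A}-1=\hat a+a^A+r$, where $r=O(\eps^2)$ has compact support. The operator $S_r$ has rank $O(\eps^{-2})$, so Lemma \ref{L:S3} gives $\|S_r\|_{S_{3/2}}\le C\eps^{-2/3}\|S_r\|_{S_3}\le C\eps^{1/3}$. By \eqref{stokes} and H\"older's inequality for traces, $r$ contributes $o(1)$ to the variance. By Proposition \ref{P:cov}, and since $Gf=\psi_A$, half the difference of the two variances is therefore
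\[
\tfrac12\Var_0X_{a^A}+\Cov_0(X_{a^A},X_{\hat a})+o(1)\to\frac1{2\pi}\|\nabla\psi_A\|_2^2+\frac1\pi\int\langle\nabla\psi_\alpha,\nabla\psi_A\rangle+\ell_\alpha(\psi_A).
\]
By Proposition \ref{P:det} and Lemma \ref{L:det}, the ratio of the determinants tends to $\cD(\alpha+A,\alpha)/\cD(\alpha,\alpha)$. Comparing with \eqref{Z} finishes the proof.
\end{proof}

\subsection{Boundary values (proof of Theorem \ref{T:height})}

We use Theorem \ref{T:SG} and Proposition \ref{P:gauge}, whose proofs in Section \ref{S:SG} are independent of the dimer model. Let $h$ have law $\PP^\SG_{\alpha,\alpha}$.

Every test function of mean zero has the form $f=-\curl A$ with $A\in C_c^\infty(\Omega)$. The fields $A$ and $\ii\nabla Gf$ have the same curl, so by Proposition \ref{P:gauge} the limit in Proposition \ref{P:zero} is $\EE e^{(h,f)}$. Hence $(h_\eps,f)\to(h,f)$ in law and in moments when $\int f=0$. Since $\cZ$ is bounded on bounded sets, \eqref{laplace} also gives, for every test function $f$,
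\begin{equation}\label{second}
\EE(h,f)^2\le C(f,Gf).
\end{equation}

Fix $n\ge2$ distinct points $\zeta_j\ne\ph(\beta^*)$ on the unit circle. For $r<1$ put $z_j=\ph^{-1}(r\zeta_j)$. Let $\varrho_j$ be a fixed smooth probability density, rescaled to the disc about $z_j$ of radius $\frac12\dist(z_j,\partial\Omega)$, and let $\varrho=\frac1n\sum_j\varrho_j$. By Koebe's theorem $(\varrho_j,G\varrho_j)\le C$. For $i\ne j$ we have $(\varrho_i,G\varrho_j)\to0$ as $r\to1$.

With $Y_j=(h_\eps,\varrho_j)$ we have the identity
\[
(h_\eps,\varrho)^2=\frac1{n(n-1)}\sum_{i\ne j}Y_iY_j+\frac1{n^2(n-1)}\sum_{i<j}(Y_i-Y_j)^2 .
\]
By Lemma \ref{L:cov}(i) and (iii), $\limsup_{\eps\to0}|\EE_aY_iY_j|\to0$ as $r\to1$. The functions $\varrho_i-\varrho_j$ have mean zero, so $\lim_{\eps\to0}\EE_a(Y_i-Y_j)^2\le C$ by \eqref{second}. Therefore
\[
\limsup_{r\to1}\,\limsup_{\eps\to0}\,\EE_a(h_\eps,\varrho)^2\le C/n,
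\]
with $C$ independent of $n$. By \eqref{second} the same bound holds for $h$. For a general test function $f$ with integral $m$, write $f=(f-m\varrho)+m\varrho$. Letting $\eps\to0$, then $r\to1$, then $n\to\infty$, shows that $Y=(h_\eps,f)$ converges in law to $(h,f)$. By linearity the finite-dimensional marginals converge.

For the moments, take $n$ even and fix $r$ close to $1$. Each $Y-mY_j$ has bounded moments of all orders, and $\EE_a\prod_jY_j$ is bounded by Lemma \ref{L:cov}(i) and (iii). Expanding $\prod_jmY_j=\prod_j(Y-(Y-mY_j))$ and using H\"older's inequality gives
\[
\EE_aY^n\le C+C(\EE_aY^n)^{1-1/n}.
\]
So all moments are bounded in $\eps$, and hence converge.

Finally, Lemma \ref{L:cov}(ii) and (iii) give $|\EE_ah_\eps(z)h_\eps(z')|\le C(1+|\log|z-z'||)$ on compact sets. The kernel of $(1-\Delta)^{-s}$ is integrable against the logarithm. So $\EE_a\|\chi h_\eps\|_{H^{-s}}^2$ is bounded for all $\chi\in C_c^\infty(\Omega)$ and $s>0$, which gives tightness. \qed

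\section{Identification with the sine-Gordon model}\label{S:SG}

\subsection{Gauge change}

Define
\[
I(B,\psi)=\int_\CC B(\zeta)\,\cC(\bar\zeta,\zeta)\big(e^{-2\ii\psi(\zeta)}-1\big)+\frac1{8\pi^2}\iint_{\CC^2}\frac{B(\zeta)B(\zeta')}{|\bar\zeta-\zeta'|^2}\big(e^{-2\ii(\psi(\zeta)+\psi(\zeta'))}-1\big).
\]
Since $\psi$ is odd, the second integrand is controlled by $|\psi(\bar\zeta)-\psi(\zeta')|/|\bar\zeta-\zeta'|^2$. The local integral of this quantity is bounded by a local $H^1$ norm of $\psi$. So for bounded compactly supported $B$, the integrals converge absolutely and are continuous in $\psi\in H_0^1(\Omega)$. For $\psi\in C_c^\infty(\Omega)$ they converge absolutely and are continuous in $B\in L^2$.

\begin{prop}\label{P:gauge}
If $A\in L^2$ and $B$ is bounded with compact support, then
\begin{equation}\label{gauge}
\cZ(A,B)=\exp\Big(\frac1{2\pi}\|\nabla\psi_A\|_2^2+I(B,\psi_A)\Big)\cD\big(0,Be^{-2\ii\psi_A}\big).
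\end{equation}
Consequently, for all $B\in L^2$, $\cZ(A,B)$ depends on $A$ only through $\curl A$.
\end{prop}

\begin{proof}
By continuity we may take $A\in C_c^\infty$. Under $(A,B)\mapsto(sA,sB)$ both sides extend to entire functions of $s$, so we may also take $A$ and $B$ small. Expand
\[
\log\cD(A,B)=-\sum_{n\ge3}\frac1n\Tr\big((A-BR)\cC\big)^n
\]
according to the number $m$ of factors $B$. The terms with $m=0$ vanish, because the kernel \eqref{kernel} is zero on the diagonal for $j\ge2$. By cyclicity, the terms with a given $m\ge1$ sum to
\[
\frac{(-1)^{m-1}}m\sum_{\substack{j_1,\dots,j_m\ge0\\ m+j_1+\dots+j_m\ge3}}\Tr\prod_{i=1}^mBR\,\cC(A\cC)^{j_i}.
\]
By \eqref{kernel}, summing over all $j_i\ge0$ multiplies each kernel $\cC(\bar\zeta,\zeta')$ by $e^{\lambda(\bar\zeta)-\lambda(\zeta')}$. In a cyclic product this replaces $B$ by $Be^{\bar\lambda-\lambda}=Be^{-2\ii\psi_A}$.

So the terms with $m\ge3$ give $\log\cD(0,Be^{-2\ii\psi_A})$. For $m=2$ the term $j_1=j_2=0$ is missing, and we obtain the second integral in $I$. For $m=1$ the terms $j_1=0,1$ are missing, and by \eqref{ell} we obtain the first integral in $I$ minus $\ell_B(\psi_A)$. This proves \eqref{gauge}. The last claim follows by continuity in $B$.
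\end{proof}

\subsection{Removal of the cutoff}

Let $h^t$ have law $\PP^t$. For $t<s$ we couple the fields so that $h^t-h^s$ is independent of $h^s$. Put $V_t(B)=\frac1\pi\int\langle c_te^{2\pi\ii h^t},\ii\tilde B\rangle$.

\begin{prop}\label{P:UV}
Let $B_t\to B$ pointwise, with a uniform bound and supports in a fixed compact set $\Lambda\subset\Omega$. If $\mathsf c_n$ are the cumulants of $V_t(B_t)$, then as $t\to0$,
\[
e^{-\mathsf c_1-\mathsf c_2/2}\,\EE e^{V_t(B_t)}\to\cD(0,B).
\]
\end{prop}

\begin{proof}
Write $\xi=(x,\sigma)\in\Lambda\times\{\pm1\}$ and $\mathcal E_t(\xi)=\exp(2\pi\ii\sigma h^t(x)+2\pi G_t(x,x))$. Then $V_t(B_t)=\int\mathsf z_t\mathcal E_t\,\dd\xi$, where the activities $\mathsf z_t$ are uniformly bounded and converge to
\[
\mathsf z(x,-)=\overline{\mathsf z(x,+)}=\frac{\ii\tilde B(x)}{2\pi\,\CR(x)}.
\]
Put $u_r(j,k)=4\pi\sigma_j\sigma_kp_r(x_j,x_k)$. For $t<s\le\infty$, let $\mathcal U_{t,s}(\xi_1,\dots,\xi_n)$ be the Ursell (connected) functions of the weights $\exp(-\sum_{j<k}\int_t^su_r(j,k)\dd r)$. Set $v_{t,s}=\mathcal U_{t,s}\prod_je^{2\pi G_s(x_j,x_j)}$. As a power series in $\nu$,
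\begin{equation}\label{mayer}
\log\EE\big[e^{\nu V_t(B_t)}\mid h^s\big]=\sum_{n\ge1}\frac{\nu^n}{n!}\int v_{t,s}\prod_{j=1}^n\mathsf z_t(\xi_j)e^{2\pi\ii\sigma_jh^s(x_j)}\,\dd\xi_j .
\end{equation}
For $s=\infty$ this is the cumulant expansion.

\emph{Step 1: majorants independent of $t$.} Differentiating the weights in $s$ gives the Brydges--Kennedy equation \cite{BK}: for a set $I$ of indices,
\[
\partial_sv_{t,s}(I)=-\frac12\sum_{j,k\in I}u_s(j,k)\,v_{t,s}(I)-\frac12\sum_{\emptyset\ne J\subsetneq I}\ \sum_{j\in J,\,k\in I\setminus J}u_s(j,k)\,v_{t,s}(J)v_{t,s}(I\setminus J).
\]
Here $v_{t,t}(I)=0$ for $|I|\ge2$, and $\sum_{j,k\in I}u_s(j,k)\ge0$ since $p_s$ is positive definite. Put $q_r(J,z)=\sum_{j\in J}\sigma_jp_{r/2}(x_j,z)$. The inner sum over $j\in J$, $k\in I\setminus J$ equals $4\pi\int q_s(J,z)q_s(I\setminus J,z)\dd z$.

We construct $m_s\ge|v_{t,s}|$, first for $s\le1$. For one particle take $m_s=Cs^{-1/2}$. For two particles at distance $\rho$, domination by the heat kernel of the plane gives $4\pi\int_0^sp_r\,\dd r\le\int_{\rho^2/4s}^\infty e^{-y}\dd y/y$. So we may take
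\[
m_s=C\rho^{-2}e^{-\rho^2/4s}\quad\text{(opposite charges)},\qquad m_s=Cs^{-1}e^{-\rho^2/4s}\quad\text{(equal charges)}.
\]
For $|I|\ge3$, the differential equation allows us to take
\[
m_s(I)=2\pi\int_0^s\sum_{\emptyset\ne J\subsetneq I}m_r(J)m_r(I\setminus J)\int_\Omega|q_r(J,z)q_r(I\setminus J,z)|\,\dd z\,\dd r .
\]
For $n$ particles let $M_n(s)=\sup_{\xi_1}\int m_s\,\dd\xi_2\cdots\dd\xi_n$. Let $N_n(r)$ be the larger of
\[
\sup_z\int m_r|q_r(\cdot,z)|\,\dd\xi_1\cdots\dd\xi_n\qquad\text{and}\qquad\sup_{\xi_1}\int m_r\|q_r\|_{L^1(\dd z)}\,\dd\xi_2\cdots\dd\xi_n .
\]
Then $N_n\le2nM_n$, and for $n\ge3$,
\begin{equation}\label{rec}
M_n(s)\le4\pi\int_0^s\sum_{k=1}^{n-1}\binom{n-1}{k-1}N_k(r)N_{n-k}(r)\,\dd r .
\end{equation}

Although $M_2$ is infinite, $N_2$ is bounded. Indeed, for opposite charges the interior gradient estimate for the heat equation gives
\[
|q_r(\cdot,z)|\le C\frac\rho{\sqrt r}\sum_{j=1,2}\frac1re^{-|x_j-z|^2/Cr},
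\]
and the factor $\rho$ makes the singularity integrable. We claim that $N_n(r)\le n!\,\omega_nr^{n/2-1}$. This holds for $n=1,2$ with suitable constants $\omega_1,\omega_2$. By \eqref{rec} it then holds for $n\ge3$ with $\omega_n=24\pi\sum_{k=1}^{n-1}\omega_k\omega_{n-k}$. This is a Catalan recursion, so $\omega_n\le C^n$ and
\begin{equation}\label{Mn}
M_n(s)\le C^nn!\,s^{n/2-1}\qquad(n\ge3,\ s\le1).
\end{equation}
For $s\ge1$, take for one and two particles a constant multiple of the majorants at $s=1$. Since $|p_r|+|\nabla_xp_r|\le Ce^{-\kappa r}$ for $r\ge1/2$ and $x\in\Lambda$, the same induction gives $N_n(r)\le C_ne^{-\kappa r}$ for $r\ge1$. Hence $M_n(\infty)<\infty$ for each $n\ge3$.

\emph{Step 2: the cumulants.} By dominated convergence, $\mathsf c_n\to\int\mathcal U_{0,\infty}\prod_j\mathsf z(\xi_j)\dd\xi_j$ for $n\ge3$. Map $(x,-)$ to $\zeta=g(x)$ and $(x,+)$ to $\zeta=\overline{g(x)}$. Then $\mathsf z(\xi)\dd\xi$ becomes $B(\zeta)\cC(\bar\zeta,\zeta)\dd\zeta$, with $\dd\zeta$ the area measure, and
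\[
\prod_j\cC(\bar\zeta_j,\zeta_j)\,e^{-4\pi\sum_{j<k}\sigma_j\sigma_kG(x_j,x_k)}=\prod_j\cC(\bar\zeta_j,\zeta_j)\prod_{j<k}\Big|\frac{\zeta_j-\zeta_k}{\bar\zeta_j-\zeta_k}\Big|^2=\det\big[\cC(\bar\zeta_j,\zeta_k)\big]
\]
by Cauchy's identity. The connected part of a determinant is its sum over cyclic permutations. Therefore $\mathsf c_n/n!\to-\frac1n\Tr T(0,B)^n$ for $n\ge3$.

\emph{Step 3: a uniform bound.} Fix $\nu_0>0$. By \eqref{Mn} there is $s>0$ such that, for $|\nu|\le\nu_0$ and $t<s$, the series \eqref{mayer} converges and its terms with $n\ge3$ have a bounded sum. The term $n=1$ and the equal-charge part of the term $n=2$ are bounded, as are the corresponding parts of $\mathsf c_1$ and $\mathsf c_2$.

For opposite charges, $\mathcal U_{t,\infty}=e^{4\pi G_s(x,x')}\mathcal U_{t,s}+O(1)$. So after subtracting $\nu^2\mathsf c_2/2$, what remains is, up to a bounded term,
\[
\frac{\nu^2}2\int_{\sigma\ne\sigma'}\mathsf z_t(\xi)\mathsf z_t(\xi')\,\mathcal U_{t,s}(\xi,\xi')\big(\mathcal E_s(\xi)\mathcal E_s(\xi')-e^{4\pi G_s(x,x')}\big)\,\dd\xi\,\dd\xi'.
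\]
The bracket vanishes at $x=x'$, so it is at most $C\rho(1+L)$, where $L$ is the Lipschitz constant of $h^s$ on $\Lambda$. Since $|\mathcal U_{t,s}|\le C\rho^{-2}$, the integral is at most $C(1+L)$. The variable $L$ has Gaussian tails by Fernique's theorem.

Thus the entire functions $\nu\mapsto e^{-\nu\mathsf c_1-\nu^2\mathsf c_2/2}\EE e^{\nu V_t(B_t)}$ are locally bounded, uniformly in $t$. By Step 2 and Vitali's theorem they converge to $\det_3(1-\nu T(0,B))$.
\end{proof}

\subsection{Proof of Theorem \ref{T:SG}}

Let $B$ be bounded with compact support, let $f\in C_c^\infty(\Omega)$, and put $\psi=Gf$. The Cameron--Martin formula gives
\[
\EE^t_{0,B}\,e^{(h,f)}=e^{(f,G_tf)/2\pi}\,\frac{\EE\exp V_t(Be^{-2\ii G_tf})}{\EE\exp V_t(B)}.
\]
We apply Proposition \ref{P:UV} to the numerator and the denominator. The difference of their counterterms $\mathsf c_1+\mathsf c_2/2$ converges to $I(B,\psi)$ by dominated convergence. Indeed, $G_tf\to\psi$ locally in $C^1$, so for opposite charges the singularity $\rho^{-2}$ is multiplied by a factor $O(\rho)$. With Proposition \ref{P:gauge} we obtain
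\[
\EE^t_{0,B}\,e^{(h,f)}\to\exp\Big(\frac1{2\pi}\|\nabla\psi\|_2^2+I(B,\psi)\Big)\frac{\cD(0,Be^{-2\ii\psi})}{\cD(0,B)}=\frac{\cZ(\ii\nabla\psi,B)}{\cZ(0,B)}.
\]
Apply this to $f-\curl A$ and to $-\curl A$, and divide. Since $\cZ$ depends only on the curl of its first argument, $\EE^t_{A,B}e^{(h,f)}$ converges to the right-hand side of \eqref{laplace}.

That right-hand side is finite and continuous in $(A,B,f)$, by Lemma \ref{L:det}. Pointwise convergence of everywhere finite Laplace transforms implies convergence of the finite-dimensional marginals. So, first for the data in (i) and then by approximation for all $A,B\in L^2$, \eqref{laplace} defines consistent marginals which are continuous in $f$. Minlos' theorem gives the law $\PP^\SG_{A,B}$. This proves existence, uniqueness, (i) and (ii).

The first claim of (iii) follows for bounded compactly supported $B$ from \eqref{gauge} and the identity
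\[
I(B,\psi+\psi')=I(B,\psi)+I(Be^{-2\ii\psi},\psi').
\]
It extends to all $B$ by (ii).

To see that the shift $\psi_A/\pi$ is determined by the law, it now suffices to show that for all $B\in L^2$ and $\chi\in C_c^\infty(\Omega)$,
\begin{equation}\label{large}
\log\EE^\SG_{0,B}\,e^{t(h,-\Delta\chi)}=\frac{t^2}{2\pi}\|\nabla\chi\|_2^2+o(t)\qquad(t\to\infty).
\end{equation}
The shift adds $\frac t\pi\int\langle\nabla\psi_A,\nabla\chi\rangle$ to this expansion, and can therefore be read off from it.

By continuity in $B$, \eqref{gauge} holds with $A=t\ii\nabla\chi$ for every $B\in L^2$. Dominated convergence gives $I(B,t\chi)=o(t)$. The set $\{B':|B'|\le|B|\}$ is weakly compact. On this set $B'\mapsto T(0,B')$ is continuous from the weak topology to $S_3$, as one sees from \eqref{factor} with $m=|B|$ by approximating $Y$ with finite-rank operators. Since $\cD>0$, it follows that $\log\cD(0,Be^{-2\ii t\chi})$ is bounded in $t$. This proves \eqref{large}. \qed

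\begin{thebibliography}{BMR}

\bibitem[Anc]{Anc} A. Ancona. On strong barriers and an inequality of Hardy for domains in $\RR^n$. \emph{J. London Math. Soc.} 34 (1986).

\bibitem[BW]{BW} R. Bauerschmidt and C. Webb. The Coleman correspondence at the free fermion point. \emph{J. Eur. Math. Soc.} 26 (2024).

\bibitem[BHS]{BHS} N. Berestycki and L. Haunschmid-Sibitz. Near-critical dimers and massive SLE. arXiv:2203.15717.

\bibitem[BLR]{BLR} N. Berestycki, B. Laslier and G. Ray. Dimers and imaginary geometry. \emph{Ann. Probab.} 48 (2020).

\bibitem[BMR]{BMR} N. Berestycki, S. Mason and L. Rey. Massive holomorphicity of near-critical dimers and sine-Gordon model. arXiv:2603.06498.

\bibitem[BRV]{BRV} B. Bonnefont, H. Rajam\"aki and V. Vargas. Probabilistic ultraviolet renormalization of the two-dimensional Sine-Gordon model. arXiv:2610.32927.

\bibitem[BK]{BK} D. Brydges and T. Kennedy. Mayer expansions and the Hamilton--Jacobi equation. \emph{J. Stat. Phys.} 48 (1987).

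\bibitem[CLR]{CLR} D. Chelkak, B. Laslier and M. Russkikh. Dimer model and holomorphic functions on t-embeddings of planar graphs. \emph{Proc. London Math. Soc.} 126 (2023).

\bibitem[CS]{CS} D. Chelkak and S. Smirnov. Discrete complex analysis on isoradial graphs. \emph{Adv. Math.} 228 (2011).

\bibitem[Chh]{Chh} S. Chhita. The height fluctuations of an off-critical dimer model on the square grid. \emph{J. Stat. Phys.} 148 (2012).

\bibitem[Dub]{Dub} J. Dub\'edat. Dimers and families of Cauchy--Riemann operators I. \emph{J. Amer. Math. Soc.} 28 (2015).

\bibitem[Ken]{Ken} R. Kenyon. Conformal invariance of domino tiling. \emph{Ann. Probab.} 28 (2000); Dominos and the Gaussian free field. \emph{Ann. Probab.} 29 (2001).

\bibitem[Li]{Li} Z. Li. Conformal invariance of dimer heights on isoradial double graphs. \emph{Ann. Inst. Henri Poincar\'e D} 4 (2017).

\bibitem[Mas]{Mas} S. Mason. Two-periodic weighted dominos and the sine-Gordon field at the free fermion point: I. arXiv:2209.11111.

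\bibitem[NRT]{NRT} A. Nachman, I. Regev and D. Tataru. A nonlinear Plancherel theorem with applications to global well-posedness for the defocusing Davey--Stewartson equation and to the inverse boundary value problem of Calder\'on. \emph{Invent. Math.} 220 (2020).

\bibitem[Na]{Naon} C. M. Na\'on. Abelian and non-Abelian bosonization in the path-integral framework. \emph{Phys. Rev. D} 31 (1985).

\bibitem[PVW]{PVW} S. C. Park, T. Virtanen and C. Webb. Near-critical Ising, sine-Gordon at the free fermion point, and bosonization. arXiv:2512.11304.

\bibitem[Pom]{Pom} Ch. Pommerenke. \emph{Boundary Behaviour of Conformal Maps}. Springer, 1992.

\bibitem[Rey]{Rey} L. Rey. The Doob transform and the tree behind the forest, with application to near-critical dimers. arXiv:2401.13599.

\bibitem[Sim]{Sim} B. Simon. \emph{Trace Ideals and Their Applications}, second edition. Amer. Math. Soc., 2005.

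\end{thebibliography}

\end{document}
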